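\documentclass[10pt]{amsart}

\usepackage{amssymb, amscd}
\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cstar}{{\CC^\times}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Ev}{\operatorname{Ev}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
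\newcommand{\bt}{\mathbf{t}}
\newcommand{\dla}{\langle\!\langle}
\newcommand{\dra}{\rangle\!\rangle}

\begin{document}

\title[Lagrangian Cones of Symmetric Products]{The Lagrangian Cones of
  Symmetric Products and $S^1$-Equivariant Gromov--Witten Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Coates obtained Givental's Lagrangian cone for a smooth projective
  variety $X$ by equivariant push-forward from spaces of curves in
  $X\times\PP^1$ which have genus zero and degree one over $\PP^1$. We
  remove both restrictions. Curves of arbitrary genus and of degree $k$
  over $\PP^1$ sweep out the Lagrangian cone of the orbifold $\Sym^kX$.
  They give the whole cone once the genus-counting variable is inverted.
  The push-forward is a vertex operator applied to the Hodge potential of
  $X$, so this is a mirror theorem for all symmetric products of any $X$.
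  The dilaton shift becomes a non-linear change of variables which
  identifies, in every genus, the Gromov--Witten theory of $\Sym^kX$ with
  the descendant theory of the product of $X$ with a moving curve.
\end{abstract}

\maketitle

\section{Introduction}

Givental's quantization formalism \cite{Giv01,Giv04} has a classical half
and a quantum half. The genus-zero Gromov--Witten invariants of a smooth
projective variety $X$ define a Lagrangian cone in the symplectic space
$H^\bullet(X)(\!(z^{-1})\!)$, and the invariants of all genera define a
vector $\cD_X$ in the associated Fock space. Both halves depend on the
dilaton shift $q(z)=t(z)-z$. Coates \cite{Coates}, building on work of
Braverman \cite{Braverman}, gave a geometric account of the classical half.
He considered genus-zero stable maps to $X\times\PP^1$ which have degree
one over $\PP^1$ and have no special points over $\infty$. He proved that
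the cone is the equivariant push-forward of
\[
(-z)\sum_{n,d}\frac{Q^d}{n!}\prod_{i=1}^n\ev_i^\star t(\psi_i)
\]
under evaluation at $\infty$, and that two unstable fixed loci produce the
dilaton shift.

In this paper we determine what the construction gives for curves of every
genus and of every degree $k$ over $\PP^1$. The fiber of such a curve over
$\infty$ is a set of points of $X$ with multiplicities adding up to $k$, so
the push-forward takes values in the orbifold cohomology of
$\Sym^kX=[X^k/\fS_k]$. We weight each branch point by a variable $u$, and
we allow insertions which involve several marked points lying over one
point of $\PP^1$. There are three results.
\begin{itemize}
\item The push-forward lies on the Lagrangian cone $\cL_k$ of $\Sym^kX$. We
  describe its image exactly: after inverting $u$ it is the general point
  of $\cL_k$ (Theorem~\ref{thm:cone}).
\item The push-forwards for all $k$ are the coefficients of one vertex
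  operator applied to the Hodge potential of $X$, which is an explicit
  transform of $\cD_X$ (Theorem~\ref{thm:vertex}).
\item The part of the push-forward which is polynomial in $z$ is a change of
  variables. It turns the genus-$h$ invariants of $\Sym^kX$ into the
  descendant invariants of $X\times C$, where $C$ is a moving curve of
  genus $h$ (Theorem~\ref{thm:allgenus}).
\end{itemize}
No hypothesis on $X$ is needed, and odd cohomology is included. The first
two results together give a closed parametrization of $\cL_k$ in terms of
$\cD_X$. For $k=1$ and $u=0$ they reduce to Coates's theorem. When $X$ is a
point and there are no insertions they reduce to the ELSV formula
\cite{ELSV}.

The idea of the proof is this. Without marked points or branch points, a
curve in $X\times C$ is essentially a map from $C$ to $\Sym^kX$. We switch
on the marked points and the branch points together, by giving each a
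weight $s$. Differentiating in $s$ singles out one of them, and we let $C$
sprout a copy of $\PP^1$ at that point. Localization on this $\PP^1$
replaces the chosen point by an orbifold insertion. The outcome is a
first-order differential equation in $s$, which is solved by a translation.
This proves the third result, and the first follows from its genus-zero
case and a triangularity argument.

The closest earlier work is that of Nabijou and of Nesterov. Nabijou
\cite{Nabijou} compactified Coates's spaces by relative stable maps, still
in genus zero and degree one. He found that the fundamental solution matrix
appears, and we borrow his use of polynomiality in $z$. Nesterov
\cite{Nesterov} discovered that localization on $X\times\PP^1$ in degree
$k$ defines an $I$-function for $\Sym^kX$. By wall-crossing he proved an
equivalent form of the case of Theorem~\ref{thm:allgenus} in which the
source curves carry no insertions. That case corresponds to a single point
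of $\cL_k$. What is added here is the descendant insertions, the fact that
they fill out the cone, and the resulting formula for the cone. Our proof
does not use wall-crossing. A mirror theorem for $\Sym^k\PP^r$ was given by
Silversmith \cite{Silversmith}, using the torus action. In the opposite
direction to ours, Costello \cite{Costello} expressed the genus-$g$
invariants of $X$ through genus-zero invariants of $\Sym^{g+1}X$. An
algorithm in our direction is to be expected from the fact that Hurwitz
cycles over rational curves are tautological \cite{FP05}; the point of
Theorems~\ref{thm:cone} and~\ref{thm:vertex} is that there is a closed
formula.

Several of the techniques are also well known. Descendants were traded for
relative conditions by Okounkov and Pandharipande \cite{OP}, and our
triangularity argument is modelled on those in \cite{OP,MP}. The
localization proof of the ELSV formula is due to Fantechi--Pandharipande
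and Graber--Vakil \cite{FaP,GV03}. Our multi-point insertions are geometric
versions of the operators used to build big $I$-functions in
\cite{CFK,Giv16}.

Section~\ref{sec:formalism} recalls Givental's formalism.
Section~\ref{sec:localization} defines the push-forward, states
Theorems~\ref{thm:cone} and~\ref{thm:vertex}, and proves
Theorem~\ref{thm:vertex}. Section~\ref{sec:degeneration} proves
Theorems~\ref{thm:allgenus} and~\ref{thm:cone}. The comparison of virtual
classes which gives the initial condition at $s=0$ is in the Appendix.

\section{Givental's Formalism for Symmetric Products}
\label{sec:formalism}

Throughout, $X$ is a connected smooth complex projective variety.
Cohomology has complex coefficients and is regarded as a super vector
space; we suppress the signs given by the Koszul rule. For a vector space
$V$ we write $V[\![Q,u,y]\!]$ for formal series in the Novikov monomials
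$Q^d$, where $d\in H_2(X;\ZZ)$ is effective, in a variable $u$, and in any
finite set $y$ of auxiliary variables of either parity. Such a series is
\emph{small} if it is even and has no constant term.

\subsection{The Hodge potential}

Let $X_{g,n,d}$ be the moduli space of stable maps to $X$, and let
$\lambda_i$ be the Chern classes of the Hodge bundle on it. Choose a
homogeneous basis $\{\gamma_\alpha\}$ of $H^\bullet(X)$ with $\gamma_1=1$,
let $g^{\alpha\beta}$ be the inverse of the Poincar\'e pairing, and put
$t(\psi)=\sum t_j^\alpha\gamma_\alpha\psi^j$. The \emph{Hodge potential} is
\[
\cE_X(t)=\exp\Bigg(\sum_{g,n,d}\frac{\hbar^{g-1}Q^d}{n!}
\int_{[X_{g,n,d}]^{vir}}
\Big(1+\frac{\lambda_1}{z}+\cdots+\frac{\lambda_g}{z^g}\Big)
\prod_{i=1}^n\ev_i^\star t(\psi_i)\Bigg).
\]
Omitting the $\lambda_i$ gives the total descendant potential $\cD_X$. By a
theorem of Faber and Pandharipande \cite{FP00}, up to a factor independent
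of $t$ we have
\begin{equation}\label{eq:FP}
\cE_X=\exp\Bigg(\sum_{j\ge1}\frac{B_{2j}\,z^{1-2j}}{2j(2j-1)}\,D_j\Bigg)\cD_X,
\end{equation}
where the $B_{2j}$ are the Bernoulli numbers and
\[
D_j=\frac{\partial}{\partial t^1_{2j}}
-\sum_{i,\alpha}t_i^\alpha\frac{\partial}{\partial t^\alpha_{i+2j-1}}
+\frac\hbar2\sum_{i=0}^{2j-2}\sum_{\alpha,\beta}(-1)^ig^{\alpha\beta}
\frac{\partial^2}{\partial t_i^\alpha\,\partial t^\beta_{2j-2-i}}.
\]
These operators are quantized quadratic Hamiltonians \cite{Giv01}.

\subsection{Gromov--Witten invariants of symmetric products}

Fix $k\ge1$. The orbifold cohomology of $\Sym^kX$ is
\[
H_k=\bigoplus_{\mu}H^\bullet\big(X^{\ell(\mu)}\big)^{\Aut\mu},
\]
where $\mu$ runs over partitions of $k$ and $\ell(\mu)$ is the number of
parts. The summands, or \emph{sectors}, are orthogonal for the orbifold
Poincar\'e pairing, and on the sector $\mu$
\[
(a,a')=\frac1{|\Aut\mu|\prod_i\mu_i}\int_{X^{\ell(\mu)}}a\cup a'.
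\]
Let $\{\phi_\alpha\}$ and $\{\phi^\alpha\}$ be dual bases of $H_k$. Let $A$
be the operator which multiplies the sector $\mu$ by
\[
A(\mu)=k-\ell(\mu).
\]
Givental's space is $\cH=H_k(\!(z^{-1})\!)[\![Q,u,y]\!]$, with symplectic
form $\Omega(f,g)=\Res_{z=0}(f(-z),g(z))\,dz$. It is the direct sum of
$\cH_+=H_k[z][\![Q,u,y]\!]$ and the subspace $\cH_-$ of series in negative
powers of $z$. We write $[f]_+$ for the projection to $\cH_+$.

A twisted stable map to $\Sym^kX$ consists of a $k$-sheeted \'etale cover of
a twisted curve together with a map from the cover to $X$
\cite[Section~2]{Costello}. By its degree we mean the class
$d\in H_2(X;\ZZ)$ of the latter map. For $a_1,\dots,a_N\in\cH_+$ and small
$\tau\in\cH_+$ we set
\[
\dla a_1(\psi),\dots,a_N(\psi)\dra_h^\tau
=\sum_{m,d}\frac{Q^d}{m!}
\big\langle a_1(\psi),\dots,a_N(\psi),\tau(\psi),\dots,\tau(\psi)
\big\rangle^{\Sym^kX}_{h,N+m,d}.
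\]
The brackets on the right are the genus-$h$ orbifold Gromov--Witten
invariants. They are integrals over the stacks of twisted stable maps of
\cite{AGV}, with $\psi$-classes taken from the coarse curves.

\subsection{The genus-zero picture}

The Lagrangian cone $\cL_k\subset\cH$ of $\Sym^kX$ consists of the points
\[
f_\tau=-z+\tau(z)+\sum_\alpha
\Big\langle\!\!\Big\langle\frac{\phi_\alpha}{-z-\psi}
\Big\rangle\!\!\Big\rangle_0^\tau\phi^\alpha,
\qquad\tau\in\cH_+\text{ small}.
\]
The tangent space to $\cL_k$ at $f_\tau$ is Lagrangian, contains $f_\tau$,
and is preserved by multiplication by $z$ \cite{CG,Giv04,Tseng}. We use
this through the following criterion. Let $S_\tau$ be the $z$-linear
operator on $\cH$ such that
\[
S_\tau a=a+\sum_\alpha
\Big\langle\!\!\Big\langle\frac{a}{z-\psi},\phi_\alpha
\Big\rangle\!\!\Big\rangle_0^\tau\phi^\alpha,\qquad a\in H_k.
\]

\begin{lemma}\label{lem:criterion}
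If $f\in\cH$ satisfies $[f]_+=\tau-z$ and $S_\tau f\in\cH_+$, then
$f=f_\tau$.
\end{lemma}

\begin{proof}
Let $v$ be the derivative of $f_\tau$ in the direction $a\in H_k$. Then
$(S_\tau f_\tau,a)=(f_\tau(z),v(-z))$. This contains no negative powers of
$z$, because $\Omega(z^jv,f_\tau)=0$ for all $j\ge0$. Hence
$S_\tau(f-f_\tau)\in\cH_+$. But $f-f_\tau\in\cH_-$, and
$S_\tau=1+O(z^{-1})$ is an automorphism of $\cH_-$.
\end{proof}

\section{The Localization Calculation}
\label{sec:localization}

\subsection{The push-forward in degree $k$}\label{sec:push}

Consider stable maps $f\colon\Sigma\to X\times\PP^1$ of bidegree $(d,k)$
with $n$ marked points. The curve $\Sigma$ may be disconnected, but each
connected component is required to surject onto $\PP^1$. We also require
that $f^{-1}(X\times\{\infty\})$ be a finite set of unmarked smooth points.
The multiplicities of these points form a partition $\mu$ of $k$. The
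\emph{number of branch points} of $f$ is
\begin{equation}\label{eq:b}
b=k+\ell(\mu)+\sum_{\Sigma'}\big(2g(\Sigma')-2\big),
\end{equation}
where $\Sigma'$ runs over the connected components of $\Sigma$. There are
at most $\ell(\mu)$ of these, so
\begin{equation}\label{eq:bound}
b\ge A(\mu).
\end{equation}
Equality holds exactly when every $\Sigma'$ has genus zero and has one
point over $\infty$.

Let $G_{n,b,d}$ be the disjoint union over $\mu$ of the moduli spaces of
these maps. It is open in a space of stable maps relative to
$X\times\{\infty\}$, and inherits its obstruction theory. Let $\Cstar$ act
on $\PP^1$ so that the tangent line at $0$ has Euler class $-z$. Ordering
the points over $\infty$ gives an $\Aut\mu$-cover of the moduli space with a
map to $X^{\ell(\mu)}$, so each $a\in H_k$ defines a class
$\ev_\infty^\star a$ on $G_{n,b,d}$. The fixed loci $F\subset G_{n,b,d}$ are
proper. As in \cite{Braverman,Coates}, we define the push-forward of an
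equivariant class $\eta$ by the virtual localization formula \cite{GP}:
\[
\big(\Ev_\infty\eta,\,a\big)=\sum_F\int_{[F]^{vir}}
\frac{\eta\cup\ev_\infty^\star a}{\mathbf e(N_F^{vir})}.
\]

An \emph{insertion} is a small element
\[
\bt=\sum_{r\ge1}\bt_r\in\Big(\bigoplus_{r\ge1}
H^\bullet(X^r)[\psi_1,\dots,\psi_r]^{\fS_r}[z]\Big)[\![Q,u,y]\!].
\]
For a set $B$ of $r$ marked points, let $\bt_B(z)$ be the class obtained
from $\bt_r$ by using the evaluation maps to $X$ and the $\psi$-classes at
those points. Put
\begin{equation}\label{eq:Theta}
\Theta_n(\bt)=\sum_{\pi}\prod_{B\in\pi}(-z)^{|B|-1}\,\bt_B(z),
\end{equation}
where $\pi$ runs over the set partitions of $\{1,\dots,n\}$. The factor
$(-z)^{|B|-1}$ is the class of the diagonal in $\CC^B$, so it constrains the
points of $B$ to lie over a single point of $\CC=\PP^1-\{\infty\}$. If
$\bt=\bt_1=t(\psi)$ then $\Theta_n=\prod_i\ev_i^\star t(\psi_i)$ is the
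class used by Coates. Define $I_k(\bt)\in\cH$ and $\tau(\bt)\in\cH_+$ by
\begin{equation}\label{eq:I}
I_k(\bt)=\Ev_\infty\Bigg(\sum_{n,b,d}\frac{u^bQ^d}{n!}\Theta_n(\bt)\Bigg),
\qquad
\tau(\bt)-z=\big[-zI_k(\bt)\big]_+ .
\end{equation}
The second equation is our version of the dilaton shift.

\begin{theorem}\label{thm:cone}
Let $X$ be a smooth projective variety and let $k\ge1$.
\begin{itemize}
\item[(a)] For every insertion $\bt$, the push-forward $-zI_k(\bt)$ lies on
  the Lagrangian cone $\cL_k$ of $\Sym^kX$. It is the point
  $f_{\tau(\bt)}$.
\item[(b)] A point $f_\tau$ of $\cL_k$ arises in this way if and only if
  $\tau=\tau(0)+u^A\xi$ for some small $\xi\in\cH_+$. It suffices to use
  insertions with $\bt_r=0$ for $r>k$.
\end{itemize}
\end{theorem}

The factor $u^A$ is forced by \eqref{eq:bound}. It only rescales the
co-ordinates on $\cH_+$, so after inverting $u$ the theorem says that the
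push-forward is the general point of $\cL_k$. No information is lost. To
extract a given genus-zero invariant of $\Sym^kX$, take $\xi$ linear in the
variables $y$, divide the relevant Taylor coefficient of
$f_{\tau(0)+u^A\xi}$ by the power of $u$ which comes from $u^A$, and set
$u=0$. We will see in \eqref{eq:initial} that $\tau(0)$ vanishes there.

The push-forward can be computed in closed form. By \eqref{eq:Theta} and
the exponential formula,
\begin{equation}\label{eq:multi}
I_k(\bt)=\exp\Bigg(\sum_{r\ge1}\frac{(-z)^{r-1}}{r!}\,\bt_r(\partial)\Bigg)
I_k(t)\Big|_{t=0},
\end{equation}
where $\bt_r(\partial)$ is obtained from $\bt_r$ by replacing each tensor
factor $\gamma_\alpha\psi^j$ by $\partial/\partial t_j^\alpha$. So we need
only treat $\bt=t(\psi)$. Let $a_1,a_2,\dots$ be general even elements of
$H^\bullet(X)$, with formal coefficients, and put
$a_\mu=a_{\mu_1}\otimes\cdots\otimes a_{\mu_\ell}$. An element of $H_k$ is
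determined by its pairings with the $a_\mu$.

\begin{theorem}\label{thm:vertex}
Put $q(z)=t(z)-z$ and
\[
\hbar=-zu^2,\qquad\epsilon_m=\frac{(mu)^{m-1}}{m!\,(-z)^m}.
\]
Then
\begin{multline*}
1+\sum_{k\ge1}\sum_{|\mu|=k}\big(I_k(t),a_\mu\big)\\
=\exp\Bigg(\sum_m\epsilon_m\big(q(\tfrac zm),a_m\big)
+\frac\hbar2\sum_{m,m'}
\frac{\epsilon_m\epsilon_{m'}\,(a_m,a_{m'})}{-\frac zm-\frac z{m'}}\Bigg)
\frac{\cE_X\Big(t+\hbar\sum_m\frac{\epsilon_ma_m}{-z/m-\psi}\Big)}{\cE_X(t)}.
\end{multline*}
\end{theorem}

Theorems~\ref{thm:cone} and~\ref{thm:vertex}, together with \eqref{eq:FP}
and \eqref{eq:multi}, parametrize every $\cL_k$ in terms of $\cD_X$.

\subsection{The Proof of Theorem \ref{thm:vertex}}

The left-hand side is the exponential of the corresponding sum over
connected curves. Write $w=-z$. A connected fixed curve consists of
$\ell\ge1$ totally ramified covers of lines $\{x\}\times\PP^1$, of degrees
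$m_1,\dots,m_\ell$, joined by a single vertex over $0$. We order the covers
and divide by $\ell!$. The power of $u$ is $u^{2g-2}\prod_iu^{m_i+1}$. The
sections of the pull-back of $T_{\PP^1}(-\infty)$ to a cover of degree $m$
have moving weights $jw/m$, where $1\le j\le m$, and the cover has $m$
automorphisms. It therefore contributes
\[
\frac1m\cdot\frac{m^m}{m!\,w^m}=u^{1-m}\epsilon_m .
\]
The contribution of the vertex is computed as in \cite{GP,GV05}. There are
four cases.

\subsubsection*{Case 1: the vertex is a stable map}
The fixed locus is $X_{g,n+\ell,d}$ with its usual virtual class, up to the
automorphisms already counted. Moving the vertex curve in the direction of
$\PP^1$ gives the factor $w^{g-1}(1+\lambda_1/z+\cdots+\lambda_g/z^g)$. The
$i$th node gives $w/(w/m_i-\psi_{n+i})$. Since $\hbar=u^2w$, the total is
\[
\frac{\hbar^{g-1}Q^d}{n!\,\ell!}\int_{[X_{g,n+\ell,d}]^{vir}}
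\Big(1+\cdots+\frac{\lambda_g}{z^g}\Big)
\prod_{i=1}^n\ev_i^\star t(\psi_i)
\prod_{i=1}^\ell\frac{\hbar\,\epsilon_{m_i}\ev_{n+i}^\star a_{m_i}}
{w/m_i-\psi_{n+i}} .
\]
These terms sum to the logarithm of the ratio of Hodge potentials in the
theorem.

\smallskip
In the other cases $g=d=0$, the vertex is a point, and the fixed locus is a
copy of $X$ with its fundamental class.

\subsubsection*{Case 2: $(\ell,n)=(1,0)$}
The infinitesimal automorphism which moves the vertex gives a factor $w/m$.
The total is $\epsilon_m(-z/m,a_m)$.

\subsubsection*{Case 3: $(\ell,n)=(1,1)$}
The vertex is the marked point, and $\psi_1$ restricts to $z/m$. The total
is $\epsilon_m(t(z/m),a_m)$. Together with Case~2 this gives
$\epsilon_m(q(z/m),a_m)$.

\subsubsection*{Case 4: $(\ell,n)=(2,0)$}
The vertex is a node, and gives $w/(w/m+w/m')$. The total is
$\frac12\hbar\,\epsilon_m\epsilon_{m'}(a_m,a_{m'})/(w/m+w/m')$.

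\medskip
Adding the four cases and exponentiating proves the theorem.\qed

\medskip
At $u=0$ and $t=0$ the formula gives $I_k=J^{\otimes k}$, where
$J=1+O(z^{-2})$ is the value of $I_1$ there. Hence
\begin{equation}\label{eq:initial}
\tau(0)\big|_{u=0}=0 .
\end{equation}
In particular $\tau(\bt)$ is small for every insertion $\bt$.

\section{The Degeneration Calculation}
\label{sec:degeneration}

\subsection{Moving targets}

We now replace $\PP^1$ by a family $\cC\to W$ of prestable curves of genus
$h$, with marked points $p_1,\dots,p_N$, over a smooth base. Let $K(\cC/W)$
be the moduli space of relative stable maps
\[
f=(f_X,f_C)\colon(\Sigma,x_1,\dots,x_n)\longrightarrow X\times C .
\]
Here $C$ is a fiber of $\cC$ which has been expanded by inserting chains of
rational curves at its nodes and marked points. The map $f_C$ has degree
$k$, is admissible over the nodes and the $p_j$, and contracts no connected
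component of $\Sigma$. The points $f_C(x_i)$ are smooth and unmarked. For
fixed discrete data this is a Deligne--Mumford stack, proper over $W$, with
a virtual class \cite{Li}. We use the model by twisted curves \cite{AF},
which gives the same invariants. The fiber over $p_j$ defines classes
$\ev_{p_j}^\star a$ for $a\in H_k$, as in Section~\ref{sec:push}. Let
$\Psi_j$ be the cotangent line class at $p_j$ of the coarse expanded curve
$C$.

Three cases have names. If $2h-2+N>0$ then $K_{h,N}$ is the space for the
universal curve over $\Mbar_{h,N}$, and $\bar\psi_j$ denotes the pull-back
of the $\psi$-class from $\Mbar_{h,N}$. The \emph{rubber space} $K_{0,2}$
parametrizes maps to chains of rational curves, modulo automorphisms of the
chain. The \emph{cap} is the space for the fixed curve $(\PP^1,\infty)$. It
is a $\Cstar$-equivariant compactification of the spaces $G_{n,b,d}$.

We need four standard properties. They come from
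\cite{Li,AF,FaP,GV05,MP}; for their use with moving targets see
\cite{FP05,PT,Nesterov}. To \emph{glue} two spaces along a pair of relative
points will mean to insert $\sum\phi_\alpha\otimes\phi^\alpha$ there and to
sum over all ways of distributing the marked points and the discrete data.
The usual multiplicities are accounted for by the pairing on $H_k$.

\begin{itemize}
\item[{\bf R1}] \emph{Branch divisor.} There is an effective relative
  Cartier divisor $\Br$ on $C$, disjoint from the nodes and the $p_j$,
  which is compatible with base change and with cutting $C$ at a node. Its
  multiplicity at $c$ is the sum, over the connected components $Z$ of
  $f_C^{-1}(c)$, of the non-negative numbers
  \[
  2g_Z-2+\sum_i(e_i+1).
  \]
  Here $g_Z$ is the arithmetic genus of $Z$, taken to be zero for a point,
  and the $e_i$ are the local degrees of the non-contracted branches which
  meet $Z$. The degree $b$ of $\Br$ is given by the Riemann--Hurwitz
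  formula. On the cap it is \eqref{eq:b}.
\item[{\bf R2}] \emph{Degeneration.} Let $W$ be proper. Suppose that a
  family over $W\times\CC$ acquires over $W\times\{0\}$ a new node, along
  which the total space is smooth, and that this node separates the curves
  into $\cC_1$ and $\cC_2$. Take a class on the moduli space for the whole
  family. Its integral over the part lying above $W\times\{1\}$ equals its
  integral over $K(\cC_1/W)\times_WK(\cC_2/W)$, glued at the node.
\item[{\bf R3}] \emph{Comparison of cotangent lines.} On $K_{h,N}$ the
  class $\Psi_j-\bar\psi_j$ is the divisor where the target is expanded at
  $p_j$. Integrals over this divisor are integrals over
  $K_{h,N}\times K_{0,2}$, glued at $p_j$.
\item[{\bf R4}] \emph{Localization on the cap.} The fixed loci of the cap
  are those of the spaces $G_{n,b,d}$, and those loci glued at $\infty$ to
  $K_{0,2}$. In the second case the virtual normal bundle gains a factor
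  with Euler class $z-\Psi$, where $\Psi$ is the cotangent class of the
  rubber at the point of gluing.
\end{itemize}

The class $\Theta_n(\bt)$ extends to all of these spaces. For a set $B$ of
marked points let $c_B=f_C(x_{\min B})$. Let $\zeta_B$ be the first Chern
class of $\omega_C(\sum p_j)$ at $c_B$. Let $\Delta_B$ be the product, over
$i\in B$ with $i\ne\min B$, of the first Chern classes of $\cO_C(c_B)$ at
$f_C(x_i)$. Put
\[
\Theta_n(\bt)=\sum_\pi\theta_\pi,\qquad
\theta_\pi=\prod_{B\in\pi}\Delta_B\cdot\bt_B(\zeta_B).
\]
On $G_{n,b,d}$ we have $\Delta_B=(-z)^{|B|-1}$ and $\zeta_B=z$, so this
agrees with \eqref{eq:Theta}.

Suppose that the target is cut into two pieces at a node. If $B$ has points
over both pieces then $\Delta_B$ vanishes. If not, then $\Delta_B$ and
$\zeta_B$ restrict to the classes of the same name on the relevant piece.
Hence $\Theta$ \emph{factorizes}: in each of R2, R3 and R4 it restricts to
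the product of the classes $\Theta$ on the two factors. In R4 the group acts
trivially on the rubber and on the curve above it, so the rubber factor
does not involve $z$.

For $a_1,\dots,a_N\in\cH_+$ define
\[
\big\langle a_1(\Psi),\dots,a_N(\Psi)\big\rangle_h^{\bt}
=\sum_{n,b,d}\frac{u^bQ^d}{n!}\int_{[K_{h,N}(n,b,d)]^{vir}}
\Theta_n(\bt)\prod_{j=1}^N\ev_{p_j}^\star a_j(\Psi_j).
\]

\begin{theorem}\label{thm:allgenus}
Suppose that $2h-2+N>0$ or that $(h,N)=(0,2)$. For every insertion $\bt$,
\[
\big\langle a_1(\Psi),\dots,a_N(\Psi)\big\rangle_h^{\bt}
=\dla a_1(\psi),\dots,a_N(\psi)\dra_h^{\tau(\bt)},
\]
where $\tau(\bt)$ is given by the dilaton shift \eqref{eq:I}.
\end{theorem}

Taking $N=0$ and using Theorem~\ref{thm:cone}(b), we see that for $h\ge2$
the entire genus-$h$ descendant potential of $\Sym^kX$ is a generating
function for invariants of $X\times C$ with no relative conditions.

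\subsection{The Proof of Theorem \ref{thm:allgenus}}

In all of our generating functions, multiply the term indexed by $b$ and
$\pi$ by $s^{b+|\pi|}$, where $|\pi|$ is the number of blocks. Denote the
results by $I^s$, $\tau^s$ and $\langle\cdots\rangle_h^s$. The coefficient
of each monomial in $Q,u,y$ is a polynomial in $s$. Define a $z$-linear
operator $S^s$ on $\cH$ by
\[
S^sa=a+\sum_\alpha\Big\langle\frac a{z-\Psi},\phi_\alpha\Big\rangle_0^s
\phi^\alpha,\qquad a\in H_k .
\]
Steps 1--4 will show that
\begin{equation}\label{eq:flow}
\frac d{ds}\big\langle a_1(\Psi),\dots,a_N(\Psi)\big\rangle_h^s
=\Big\langle a_1(\Psi),\dots,a_N(\Psi),\frac{d\tau^s}{ds}(\Psi)
\Big\rangle_h^s .
\end{equation}

\subsubsection*{Step 1: choosing a point}
Consider the divisor
\[
D_\pi=\Br+\sum_{B\in\pi}c_B
\]
on $C$. It has degree $b+|\pi|$. Given a family of targets with a section
$\sigma$ which avoids the nodes and the $p_j$, put
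\[
\Theta_n^+=\sum_\pi\theta_\pi\cdot\sigma^\star c_1\big(\cO_C(D_\pi)\big).
\]

Let $W=\Mbar_{h,N+1}$ and let $\cC\to W$ be the universal curve. Take the
first $N$ sections as the relative points $p_j$ and the last one as
$\sigma$. A point of $K(\cC/W)$ is a map of the kind parametrized by
$K_{h,N}$ together with a smooth unmarked point $\sigma$ of $C$, except that
$\sigma$ now counts towards stability. Let $U$ be the open set where the map
is stable without $\sigma$. Then $U$ is the complement of the nodes and the
$p_j$ in the universal target over $K_{h,N}$, and its virtual class is pulled
back from $K_{h,N}$.

The canonical section of $\sigma^\star\cO_C(D_\pi)$ vanishes where
$\sigma\in D_\pi$. There the component of $C$ containing $\sigma$ carries a
branch point or the image of a marked point, so the zero locus lies in $U$.
It is therefore the universal divisor $D_\pi$, which is finite and flat of
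degree $b+|\pi|$ over $K_{h,N}$. It follows that $s$ times the left-hand
side of \eqref{eq:flow} is given by the formula defining
$\langle\cdots\rangle_h^s$, with $K_{h,N}$ replaced by $K(\cC/W)$ and
$\Theta$ replaced by $\Theta^+$.

\subsubsection*{Step 2: degeneration}
Blow up $\cC\times\CC$ along $\sigma\times\{0\}$, and extend $\sigma$ by the
strict transform of $\sigma\times\CC$. Over $W\times\{0\}$ the new family is
the union of $\cC$ and the projective completion of the tangent line
$T_\sigma\cC$. The section at infinity of the latter is attached to the last
marked point of $\cC$, and $\sigma$ specializes to the zero section.

Now apply R2. The first factor is $K_{h,N+1}$. The second is the bundle over
$W$ associated to $T_\sigma\cC$ with fiber the cap. The class $\Theta^+$
restricts to $\Theta$ on the first factor times $\Theta^+$ on the second.
Let $P(z)\in\cH_+$ be the equivariant push-forward from the cap, under
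evaluation at $\infty$, of the generating series for $\Theta^+$. It has no
negative powers of $z$ because the cap is proper. Integration along the
fibers of the associated bundle substitutes
$c_1(T_\sigma\cC)=-\bar\psi_{N+1}$ for $-z$. Thus
\begin{equation}\label{eq:step2}
s\frac d{ds}\big\langle a_1(\Psi),\dots,a_N(\Psi)\big\rangle_h^s
=\big\langle a_1(\Psi),\dots,a_N(\Psi),P(\bar\psi)\big\rangle_h^s .
\end{equation}

\subsubsection*{Step 3: localization}
We compute $P$ using R4. On a fixed locus, the part of $D_\pi$ which does
not lie on the rubber is $(b_0+|\pi_0|)\cdot[0]$, where $b_0$ and $|\pi_0|$
count the branch points and the blocks over $0$. So
$\sigma^\star c_1(\cO_C(D_\pi))$ restricts to $-z(b_0+|\pi_0|)$. Since
$\Theta$ factorizes,
\[
P=S^s\Big(-z\,s\frac{dI^s}{ds}\Big).
\]
Now $P=[P]_+$ and $S^s$ preserves $\cH_-$. By \eqref{eq:I}, therefore,
\begin{equation}\label{eq:step3}
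P=\Big[S^s\Big(s\frac{d\tau^s}{ds}\Big)\Big]_+ .
\end{equation}

\subsubsection*{Step 4: from $\bar\psi$ to $\Psi$}
This is the argument of Kontsevich and Manin \cite{KM}. By R3 and
factorization, for $a\in H_k$ we have
\[
\big\langle\dots,a\Psi^{i+1}\bar\psi^j\big\rangle^s_h
=\big\langle\dots,a\Psi^i\bar\psi^{j+1}\big\rangle^s_h
+\sum_\alpha\big\langle a\Psi^i,\phi_\alpha\big\rangle^s_0
\big\langle\dots,\phi^\alpha\bar\psi^j\big\rangle^s_h .
\]
Iterating this gives
$\langle\dots,v(\Psi)\rangle^s_h=\langle\dots,[S^sv]_+(\bar\psi)\rangle^s_h$
for all $v\in\cH_+$. Take $v=s\,d\tau^s/ds$, use \eqref{eq:step2} and
\eqref{eq:step3}, and divide by $s$. This proves \eqref{eq:flow}.

\subsubsection*{Step 5: integration}
Equation \eqref{eq:flow}, applied with $N+m$ relative points for each $m$,
shows that
\[
\sum_{m\ge0}\frac1{m!}\big\langle a_1(\Psi),\dots,a_N(\Psi),
\underbrace{(\tau^1-\tau^s)(\Psi),\dots,(\tau^1-\tau^s)(\Psi)}_{m}
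\big\rangle_h^s
\]
is independent of $s$. At $s=1$ it is the left-hand side of the theorem. At
$s=0$ we have $\tau^0=0$ by \eqref{eq:initial}, and only the spaces with
$n=b=0$ contribute. By the Proposition in the Appendix, integrals over these
spaces are Gromov--Witten invariants of $\Sym^kX$. Since
$\tau^1=\tau(\bt)$, the value at $s=0$ is the right-hand side of the
theorem.\qed

\subsection{The Proof of Theorem \ref{thm:cone}}

\subsubsection*{Part (a)}
By R4 and factorization, the push-forward from the cap of
$\sum u^bQ^d\Theta_n(\bt)/n!$ is $S^1I_k(\bt)$. This lies in $\cH_+$ because
the cap is proper. Theorem~\ref{thm:allgenus} for $(h,N)=(0,2)$ says that
$S^1=S_{\tau(\bt)}$. Lemma~\ref{lem:criterion} now gives
$-zI_k(\bt)=f_{\tau(\bt)}$.

\subsubsection*{Part (b)}
The condition is necessary by \eqref{eq:bound}. To show that it is
sufficient we construct one insertion for each vector in a basis of $H_k$.

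A \emph{weighted partition} $\nu$ is a multiset of pairs $(m,\gamma_\alpha)$
in which the integers $m$ form a partition of $k$ and no pair with
$\gamma_\alpha$ odd is repeated. Symmetrizing the tensor product of the
classes $\gamma_\alpha$ gives a vector $v_\nu\in H_k$, and these vectors
form a basis. Call the pair $(1,1)$ \emph{trivial}. Let
$(m_1,\delta_1),\dots,(m_r,\delta_r)$ be the non-trivial pairs of $\nu$; if
there are none, take $r=1$ and $(m_1,\delta_1)=(1,1)$. In either case
$r\le k$ and $\sum(m_i-1)=A(\nu)$. Write $\nu'<\nu$ if $A(\nu')<A(\nu)$, or
if $A(\nu')=A(\nu)$ and $\nu'$ has fewer non-trivial pairs than $\nu$.

Let $P_\nu\in\cH_+$ be the push-forward from the cap with $r$ marked points
of
\[
\sum_{b,d}u^bQ^d\prod_{i=1}^r
\ev_i^\star\big(\delta_i\otimes[0]\big)\,\psi_i^{m_i-1}.
\]
Here $\ev_i$ maps to $X\times\PP^1$ and $[0]$ is the equivariant class of
the point $0$. By \eqref{eq:bound}, $u^{-A}P_\nu$ has no pole in $u$.

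\begin{lemma}\label{lem:basis}
The vectors $u^{-A}P_\nu$ form a basis of $\cH_+$ over
$\CC[z][\![Q,u,y]\!]$.
\end{lemma}

\begin{proof}
It is enough to show that at $Q=u=0$ the vector $u^{-A}P_\nu$ is a non-zero
constant multiple of $v_\nu$ plus a $\CC[z]$-linear combination of the
$v_{\nu'}$ with $\nu'<\nu$.

At $Q=u=0$ its component in the sector $\mu$ comes from maps with $d=0$ and
$b=A(\mu)$. Such a map has one connected component for each part $\mu_j$.
This component has genus zero, is totally ramified over $\infty$, and maps
to a point of $X$. There are no obstructions in the direction of $X$, and
the invariants of the cap are products over connected components. Suppose
that the $j$th component carries the set $B_j$ of marked points. It
contributes the class $\prod_{i\in B_j}\delta_i$ on the $j$th factor of
$X^{\ell(\mu)}$, multiplied by an equivariant relative invariant of
$(\PP^1,\infty)$. That invariant is the integral of a class of degree
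$\sum_{i\in B_j}m_i$ over a proper space of virtual dimension
$\mu_j-1+|B_j|$. So it is a multiple of $z^{n_j}$, where
\[
n_j=\sum_{i\in B_j}(m_i-1)-(\mu_j-1),
\]
and it vanishes if $n_j<0$.

As $\sum_jn_j=A(\nu)-A(\mu)$, only sectors with $A(\mu)\le A(\nu)$ occur.
Suppose that $A(\mu)=A(\nu)$. Then every $n_j$ is zero, so each component
without marked points has degree one and gives a trivial pair. If two marked
points lie on the same component, the result is a combination of vectors
with fewer than $r$ non-trivial pairs. Otherwise the $i$th marked point lies
alone on a component of degree $m_i$. The corresponding invariant of
$(\PP^1,\infty)$ is $1/m_i!$ \cite{OP}. These terms therefore add up to a
positive multiple of $v_\nu$.
\end{proof}

For each $\nu$ let $\bt^\nu$ be the sum of the images of
$\bigotimes_{i=1}^r\delta_i\psi_i^{m_i-1}$ under the elements of $\fS_r$.
Consider insertions
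\[
\bt=\sum_\nu c_\nu\,\bt^\nu,\qquad c_\nu\in\CC[z][\![Q,u,y]\!].
\]
Here $c_\nu$ has the parity of $v_\nu$ and has no constant term. The part of
$-zI_k(\bt)$ which is linear in the $c_\nu$ is $\sum c_\nu V_\nu$, where
\[
V_\nu=\Ev_\infty\Bigg(\sum_{b,d}u^bQ^d\prod_{i=1}^r(-z)
\ev_i^\star(\delta_i)\,\psi_i^{m_i-1}\Bigg).
\]
The class $[0]$ restricts to $-z$ at $0$ and to zero at $\infty$. So R4 gives
$P_\nu=SV_\nu$, where $S$ is the operator $S^1$ for $\bt=0$.

A rubber map with profiles $\mu$ and $\mu'$ has
$b=\ell(\mu)+\ell(\mu')+\sum_{\Sigma'}(2g(\Sigma')-2)$. It has at most
$\ell(\mu')$ connected components, so $b\ge A(\mu')-A(\mu)$. Hence
$\widetilde S=u^{-A}Su^A$ has no pole in $u$. We have
$\widetilde S=1+O(z^{-1})$, and
\begin{equation}\label{eq:mirror}
u^{-A}\big(\tau(\bt)-\tau(0)\big)
=\Big[\widetilde S^{-1}\sum_\nu c_\nu\,u^{-A}P_\nu\Big]_+
+\big(\text{terms of degree at least $2$ in $c$}\big).
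\end{equation}
None of the terms has a pole in $u$, by \eqref{eq:bound}. The map
$v\mapsto[\widetilde S^{-1}v]_+$ is an automorphism of $\cH_+$, with inverse
$v\mapsto[\widetilde Sv]_+$. With Lemma~\ref{lem:basis}, this shows that the
linear part of \eqref{eq:mirror} is invertible. Given a small
$\xi\in\cH_+$, we can therefore make \eqref{eq:mirror} equal to $\xi$ by
solving for the $c_\nu$ order by order in $Q$, $u$ and $y$. This proves
Part~(b).\qed

\begin{example*}[The ELSV formula]
Let $X$ be a point and let $\bt=0$. Then $H_k$ is the center of the group
algebra of $\fS_k$. Let $\kappa$ be the sum of the transpositions. The
coefficient of $u^b$ in $I_k(0)$ is a multiple of $z^{-b}$ for reasons of
dimension, and Theorem~\ref{thm:vertex} gives $I_k(0)=1-u\kappa/z+O(u^2)$.
So $\tau(0)=u\kappa$, and Theorem~\ref{thm:cone} gives
\[
I_k(0)=e^{-u\kappa/z}.
\]
The right-hand side counts factorizations into transpositions, and
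Theorem~\ref{thm:vertex} expresses the left-hand side through linear Hodge
integrals. Their equality is the formula of \cite{ELSV}.
\end{example*}

\begin{remark}
Coates's explanation of the dilaton shift extends to the Heisenberg
commutation relations. Consider the linear function
$f\mapsto\sum_m\epsilon_m(f(z/m),a_m)$ on Givental's space for $X$, and
quantize it by sending the Darboux co-ordinates $q$ and $p$ to $q$ and
$\hbar\,\partial/\partial q$. The exponential of the resulting operator is
formally the product of a multiplication, a translation, and a commutator
term given by a geometric series. The multiplication is Cases 2 and~3 in the
proof of Theorem~\ref{thm:vertex}, and the translation is Case~1. The
geometric series sums to the term from Case~4, a fixed locus which cannot
occur in degree one.
\end{remark}

\begin{remark}
One might hope for a formula in terms of $\cD_X$ for the positive-genus
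invariants of $\Sym^kX$ as well. No such formula can hold for all
cohomological field theories. Let $\omega$ span $H^{11,0}(\Mbar_{1,11})$. By
\cite{PZ} there are theories $\Phi$ and $\Phi'$ which take the values
$\omega$ and $\bar\omega$. Reversing the sign of the odd-degree values of
$\Phi$ does not change the descendant potential of $\Phi\oplus\Phi'$. It
does reverse the sign of the non-zero genus-one invariant
$\int\omega\cup\bar\omega$ of $\Phi\otimes\Phi'$. This theory is a summand
of the symmetric square of $\Phi\oplus\Phi'$, just as $X\times X'$ is a
component of $\Sym^2(X\sqcup X')$. We do not know whether such examples
occur among varieties.
\end{remark}

\section*{Appendix: Contracting Rational Tails}

The following statement is the part of Nesterov's wall-crossing formula
\cite{Nesterov} in which there are no branch points. We prove it directly,
by the method of \cite{Costello,HW}.

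\begin{proposition*}
Suppose that $2h-2+N>0$ or that $(h,N)=(0,2)$. Then
\[
\int_{[K_{h,N}(0,0,d)]^{vir}}\prod_{j=1}^N\ev_{p_j}^\star a_j(\Psi_j)
=\big\langle a_1(\psi),\dots,a_N(\psi)\big\rangle^{\Sym^kX}_{h,N,d}.
\]
\end{proposition*}

We use Costello's push-forward formula in the form given by Herr and Wise
\cite[Theorem~1.1]{HW}. Suppose given a Cartesian square
\begin{equation}\label{eq:square}
\begin{CD}
K' @>>> K\\
@VVV @VVV\\
\fB' @>\rho>> \fB
\end{CD}
\end{equation}
in which $K$ and $K'$ are Deligne--Mumford stacks, $\fB$ and $\fB'$ are
Artin stacks of the same pure dimension, and $\rho$ is proper, birational
and of Deligne--Mumford type. If $K\to\fB$ has a perfect obstruction theory
and $K'\to\fB'$ is given its pull-back, then $[K']^{vir}$ pushes forward to
$[K]^{vir}$.

\begin{proof}
Let $K=K_{h,N}(0,0,d)$, and let $K'$ be the stack of twisted stable maps to
$\Sym^kX$. Both are empty if $(h,N,d)=(0,2,0)$, so we exclude that case. A
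\emph{labelling} of a curve assigns effective classes on $X$, with sum $d$,
to its irreducible components. Labelled curves form a stack which is \'etale
over the stack of prestable curves \cite{Costello}. A \emph{tail} is a tree
of unmarked rational curves attached at one node.

\emph{The stack $\fB'$.} This parametrizes twisted \'etale covers
$\Sigma'\to C'$ of degree $k$ of $N$-pointed prestable curves of genus $h$,
with a labelling of $\Sigma'$. We require every rational component of $C'$
with fewer than three special points to lie under a component with non-zero
label. The stack $\fB'$ is smooth of dimension $3h-3+N$. The virtual class
of $K'$ is defined by the obstruction theory $H^\bullet(\Sigma',f_X^\star
TX)$ relative to $\fB'$.

\emph{The stack $\fB$.} By R1, a map $\Sigma\to C$ has $b=0$ exactly when
$\Sigma$ is obtained from a twisted \'etale cover $\Sigma_0\to C$ by
attaching contracted tails at non-special points. Let $\fB$ parametrize such
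maps, where $C$ has no tails, together with a labelling of $\Sigma$. We
require every contracted component with label zero to have at least three
nodes, and every rational component of $C$ with two special points to lie
under a component with non-zero label. The map from deformations of $\Sigma$
to deformations of $\Sigma_0$ is smooth, so $\fB$ is smooth of dimension
$3h-3+N$. This is the expected dimension for relative maps to $C$, so the
virtual class of $\fB$ is its fundamental class. The obstruction theory for
maps to $X\times C$ is the sum of those for the two factors. By
functoriality of virtual pull-backs \cite{Manolache}, $[K]^{vir}$ is
therefore defined by the obstruction theory $H^\bullet(\Sigma,f_X^\star TX)$
relative to $\fB$.

\emph{The map $\rho$.} Given a point of $\fB'$, contract the tails of $C'$
to obtain $C$. In families this is done locally, by adding sections through
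the other components and stabilizing. The cover is trivial over each tail.
In the $k$ copies of the tail, contract the unstable components of label
zero to obtain $\Sigma$. This defines $\rho\colon\fB'\to\fB$. A map
$\Sigma'\to X$ with the given labels factors uniquely through $\Sigma$, and
contracting rational curves of degree zero does not change the cohomology of
$f_X^\star TX$. So we have a Cartesian square \eqref{eq:square} with
compatible obstruction theories.

The map $\rho$ is of finite type, because $d$ has only finitely many
decompositions into effective classes. It is of Deligne--Mumford type,
because each component of a tail of $C'$ either has at least three nodes or
lies under a component which survives in $\Sigma$. It restricts to an
isomorphism between the dense open substacks of $\fB'$ and $\fB$ on which
all curves are smooth.

\emph{Properness.} It suffices to check the valuative criterion for complete
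discrete valuation rings whose generic point lies in these dense open
substacks. So let $\Sigma\to\Sigma_0\to C$ be a family in $\fB$ over such a
ring. The tails of the central fiber of $\Sigma$ map to smooth points of the
central fiber of $\Sigma_0$, and $\Sigma_0\to C$ is \'etale at these points.
Each tail component with non-zero label therefore determines a closed disc
inside a residue disc of the generic fiber of $C$. There is a unique minimal
prestable model $C'\to C$ in which all of these discs occur as components.
Its new components correspond to the given discs and to the smallest discs
containing two of them in a common residue disc. Each tail component of
$\Sigma$ with label zero has at least three nodes, so it gives a disc of the
second kind. Hence $\Sigma'=\Sigma_0\times_CC'$ dominates $\Sigma$, and with
the induced labels it gives a lift to $\fB'$. Conversely, in any lift each
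component of a tail of $C'$ either lies under a non-zero label or has at
least three nodes. So $C'$ must be this minimal model, and the lift is
unique.

Thus $[K']^{vir}$ pushes forward to $[K]^{vir}$. The contractions are
isomorphisms near the marked points of $C'$ and near their preimages, so the
classes $\Psi_j$ and $\ev_{p_j}^\star a$ pull back to the corresponding
classes on $K'$. The Proposition follows from the projection formula.
\end{proof}

\end{document}
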